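# Classical simulation of interacting fermions: Polynomial Gaussian extent implies polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider interacting fermions whose state stays close to a superposition of Gaussian states, such as non-orthogonal Slater determinants, with coefficients of $\ell^1$ norm at most $L$. Rigorous simulators based on such superpositions expand every interacting gate into Gaussian gates, so their cost is generally exponential in the number of these gates. We prove that a bound on the states alone is enough. The evolution can be simulated classically in time polynomial in $L$, the number of modes, the number of gates and the inverse accuracy, without being given any decomposition of the intermediate states. The algorithm recompresses the numerical solution after each gate in a way that does not amplify earlier errors. Its main ingredient is a polynomial-time procedure that locates every Gaussian state having inverse-polynomial overlap with a given vector. We also estimate ground energies in polynomial time from a guiding state, assuming only that the ground state is close to such a superposition.

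**Keywords:** Interacting fermions, Gaussian extent, classical simulation, list decoding

## 1. Introduction

A quantum computation whose state has polynomial Schmidt rank at every step can be simulated classically in polynomial time, whatever gates it uses [1, 2]. Free fermions form another tractable model [3, 4, 5]. Their states, the Gaussian states, may be highly entangled. The departure from this model is measured by the *Gaussian extent* [6, 7]: a vector has extent at most $L^2$ if it belongs to

$$\mathcal C_L=\Big\{\sum_i a_ig_i:\ g_i\text{ Gaussian},\ \sum_i|a_i|\le L\Big\}.\tag{1}$$

In this paper, we ask whether an evolution that stays close to $\mathcal C_L$, with $L$ polynomial, can always be simulated in polynomial time. To our knowledge, this counterpart of Vidal's theorem [2] has remained open.

The known extent-based algorithms [6, 7], which build on [8], require decompositions of the inputs or of the gates. The resulting coefficient norms multiply along the circuit. Optimal gate decompositions [9] reduce the base of this exponential cost, but cannot exploit the fact that the state may remain simple. The approach of [10] follows the state itself, provided that it is sparse in one orthonormal Gaussian basis. In practice, short superpositions are maintained by variational optimization [11, 12, 13], without a global guarantee. Indeed, finding the closest Slater determinant to inverse-polynomial accuracy is NP-hard [14].

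We answer the question affirmatively. The same method estimates the ground energy from a guiding state when the ground state is close to $\mathcal C_L$. This was recently shown for ground states with polynomial $\ell^1$ norm in a fixed basis [15], whereas (1) allows unknown and unrelated orbitals in every term.

We avoid the hardness in [14] by compressing into a class larger than the Gaussian states, and several known ideas enter the construction. The greedy decomposition follows the weak regularity lemma [16], used for tomography of states with bounded extent in [17]. The subspace truncation in Section 6.4 is modeled on the matrix product state learner of [18]. Random projection of an exterior algebra appears in [19]. Describing a distribution through the Gaussian width of a set of gradients comes from nonlinear large deviations [20, 21]. The main new step is the list decoding of Gaussian states in Propositions 5 and 6.

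In Section 2 we describe the recompression scheme in an abstract setting. Section 3 recalls the facts on Gaussian states that we need. The main results and an outline of the argument are given in Section 4. The proofs follow in Sections 5 and 6, and Section 7 concludes. Technical estimates are collected in the appendices.

## 2. Time stepping with recompression

Let $\mathcal G$ be a compact set of unit vectors in a finite-dimensional Hilbert space, and define $\mathcal C_L$ by (1) with $g_i\in\mathcal G$. We call $\phi'$ an *$\eta$-recompression* of $\phi$ if the residual $r=\phi-\phi'$ satisfies

$$\|r\|\le\|\phi\|,\qquad \operatorname{Re}\langle\phi',r\rangle\ge-\eta,\qquad |\langle g,r\rangle|\le\eta\quad\text{for all }g\in\mathcal G.\tag{2}$$

**Proposition 1.** *Let $\|U_t\|\le1$, and let $\phi_t$ be an $\eta$-recompression of $U_t\phi_{t-1}$. Then $\|\phi_t\|^2\le\|\phi_{t-1}\|^2+2\eta$. For any vectors $\psi_t$, the errors $e_t=\|\phi_t-\psi_t\|$ satisfy*

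$$e_t\le e_{t-1}+\|\psi_t-U_t\psi_{t-1}\|+2\operatorname{dist}(\psi_t,\mathcal C_L)+\sqrt{2\eta(1+L)}.\tag{3}$$

The coefficient of $e_{t-1}$ is exactly one, so errors only add. Moreover, (2) does not require $\phi'$ to lie in $\mathcal C_L$ or to be a best approximation. It is enough to remove from the residual everything that correlates with $\mathcal G$.

## 3. Introduction to fermionic Gaussian states

### 3.1 Fock space and covariance matrices

The Fock space of $n$ modes is $\bigoplus_k\Lambda^k(\mathbb C^n)$, with vacuum $|0\rangle$ and creation operators $c_j^\dagger=e_j\wedge{}$. Let $N$ be the number operator and $P_k$ the projector onto $N\le k$. We write $\iota(f)$ for the adjoint of $f\wedge{}$, and $\Lambda(D)$ for the map induced by a matrix $D$. The Majorana operators are $\gamma_j=c_j+c_j^\dagger$ and $\gamma_{n+j}=i(c_j^\dagger-c_j)$, and $\gamma_S$ is their ordered product over a set $S$.

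A *Gaussian unitary* $V$ is a phase times a product of operators $e^{\theta\gamma_a\gamma_b}$ with $a\ne b$ and $\theta$ real. A *Gaussian state* is a vector $g=V|0\rangle$. These states are even; odd states are covered by adding one occupied mode.

We use the following standard facts [5].

- The covariance matrix $(\Gamma_g)_{ab}=\frac i2\langle g,[\gamma_a,\gamma_b]g\rangle$ is real, antisymmetric and orthogonal. Every such matrix is the covariance of some $g$ or $\gamma_1g$.
- The annihilator $\operatorname{Ann}(g)=\{z:\sum_az_a\gamma_ag=0\}$ has dimension $n$ and orthogonal projector $\Pi_g=(1+i\Gamma_g)/2$. Conversely, an even unit vector whose annihilator has dimension at least $n$ is Gaussian.
- For every real antisymmetric $\Gamma$ with $\|\Gamma\|\le1$, there is an even density matrix $\sigma_\Gamma$ with $\operatorname{tr}(\sigma_\Gamma\gamma_S)=\operatorname{Pf}(-i\Gamma_S)$ for even $|S|$. Its von Neumann entropy is

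$$S(\sigma_\Gamma)=n\log2-\frac12\sum_{j\ge1}\frac{\operatorname{tr}(i\Gamma)^{2j}}{2j(2j-1)}.\tag{4}$$

### 3.2 Excitations and normal form

For $g=V|0\rangle$, the operator $N_g=VNV^\dagger$ counts excitations above $g$. For two Gaussian states we define

$$d(g,h)=\langle g,N_hg\rangle=\tfrac18\|\Gamma_g-\Gamma_h\|_F^2 .$$

By the Bloch–Messiah theorem [22], there is an orthonormal basis of modes in which

$$V=e^{i\alpha}\Big(\prod_iR_i\Big)\Lambda(D),\qquad R_i=e^{\theta_i(b_i^\dagger-b_i)},\qquad b_i^\dagger=c_{2i-1}^\dagger c_{2i}^\dagger,\tag{5}$$

with $D$ unitary and $\theta_i\in[0,\pi/2]$. Then $d(g,0)=2\sum_i\sin^2\theta_i$. A pair is *heavy* if $\theta_i>\pi/4$, and *light* otherwise. There are at most $d(g,0)$ heavy pairs, and

$$\omega=\sum_{i\text{ light}}\tan\theta_i\;e_{2i-1}\wedge e_{2i}\qquad\text{satisfies}\qquad\|\omega\|^2\le d(g,0).\tag{6}$$

**Lemma 1.** *For Gaussian states $g,h$ and an absolute constant $C$,*

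$$\|2^{-N_g}2^{-N_h}\|\le e^{-d(g,h)/10},\qquad\|6^{N_g}12^{-N_h}\|\le e^{Cd(g,h)}.$$

*In particular, $\|(1-P_k)g\|\le6^{-k}e^{Cd(g,0)}$.*

The proof is given in Appendix A.

## 4. Simulation at bounded Gaussian extent

### 4.1 Notation and assumptions

We count exact real arithmetic operations, and allow Gaussian sampling and standard matrix factorizations at polynomial cost. In this model, products of Gaussian unitaries and the form (5), including phases, are computable in polynomial time [6, 8]. We take $J,L\ge1$ and $0<\varepsilon\le1/4$, and use two hypotheses.

- **(H1)** The unit vector $\psi_0$ is given as a combination of at most $J$ Gaussian states. Each input operator is given as a combination of at most $J$ Gaussian unitaries. In each case the coefficients have $\ell^1$ norm at most $J$.
- **(H2)** The operators $U_1,\dots,U_T$ have norm at most one, and $\psi_t=U_t\cdots U_1\psi_0$ satisfies $\operatorname{dist}(\psi_t,\mathcal C_L)\le\delta_t$.

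Every even monomial $\gamma_S$ is a Gaussian unitary. Hence (H1), with polynomial $J$, covers all parity-preserving gates on $O(\log n)$ modes and all two-body Hamiltonians.

We fix a large absolute integer $\kappa$. For an integer $\ell\ge\log n$, sufficiently large in terms of $\kappa$, set

$$\eta=e^{-\ell},\qquad K=\kappa\ell,\qquad m=2\kappa^2\ell,\qquad\Delta=\ell\sqrt\kappa\log\kappa.$$

The positive constants $C,c$, and those implicit in $O(\cdot)$, depend on neither $\kappa$ nor $\ell$. In the propositions, *polynomial* means at most $e^{C(\kappa)\ell}$.

A *program* of degree $2j$ is a matrix product $\Omega_1\wedge\cdots\wedge\Omega_j$, where the entries lie in $\Lambda^2(\mathbb C^n)$, $\Omega_1$ is a row and $\Omega_j$ is a column. Its *width* is the largest matrix dimension. Scalars are programs of degree zero.

A *packet* is a vector $Vf$, where $V$ is a Gaussian unitary and $f$ is a program of degree at most $K$, width at most $e^{8K}$ and norm at most one. Its *center* is $V|0\rangle$. A *packet sum* is a combination of polynomially many packets, and its *weight* is the $\ell^1$ norm of the coefficients.

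### 4.2 Main results and discussion

**Theorem 2.** *Assume (H1) and (H2). Given $L$ and $\varepsilon$, a randomized classical algorithm running in time $\operatorname{poly}(n,T,J,L,1/\varepsilon)$ outputs a packet sum $\phi_T$ such that, with probability at least $1-\varepsilon$,*

$$\|\phi_T-\psi_T\|\le\varepsilon+2\sum_{t=1}^T\delta_t.$$

*Within the same bounds, $\langle\phi_T,V\phi_T\rangle$ can be estimated to additive error $\varepsilon$ for any Gaussian unitary $V$.*

**Theorem 3.** *Let $\psi_0$ and a Hamiltonian $0\preceq H\preceq\frac12$ be given as in (H1), together with $L$, $\varepsilon$ and $\mu>0$. Suppose that $H$ has a unit ground state $\psi$ with*

$$|\langle\psi,\psi_0\rangle|\ge\mu,\qquad\operatorname{dist}(\psi,\mathcal C_L)\le\mu\varepsilon/8.$$

*Then the ground energy can be estimated to error $\varepsilon$, with probability at least $1-\varepsilon$, in classical time $\operatorname{poly}(n,J,L,1/\mu,1/\varepsilon)$.*

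We make the following remarks.

- The projector onto prescribed occupations of any set of modes is an average of even Majorana monomials with phases. Theorem 2 therefore gives all such output probabilities to additive accuracy.
- For $\|H\|\le J$, the contraction $(1-i\tau H)/\sqrt{1+\tau^2J^2}$ differs from $e^{-i\tau H}$ by $O(\tau^2J^2)$. By (3), the algorithm also simulates, in polynomial time, a Schrödinger evolution that stays in $\mathcal C_L$.
- Theorem 3 requires no spectral gap and makes no assumption on the other eigenstates.
- The exponents are very large. We do not track rounding errors, and we do not claim sampling from the full output distribution.

### 4.3 Outline of the proof

The argument consists of the following steps:

- Estimate inner products of packets by Monte Carlo (Proposition 4).
- Locate the Gaussian states correlated with a vector, first on $m$ modes and then on $n$ modes (Propositions 5 and 6).
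- Build a correlated packet near each location (Proposition 7).
- Subtract packets greedily (Proposition 8), and apply Proposition 1.

Identify $f=\sum_Sf_Se_S\in\Lambda^k$ with the multilinear form

$$f(y)=(k!)^{-1/2}\sum_Sf_S\det y_S,\qquad y=(y_1,\dots,y_k)\in(\mathbb R^n)^k .$$

For standard Gaussian $y$ we have $\langle f,f'\rangle=\mathbb E\,\overline{f(y)}f'(y)$. We call $f$ *accessible* if $k=O(K)$ and we have a polynomial-time randomized procedure whose output $X$ satisfies

$$\mathbb E[X\mid y]=f(y),\qquad\|X\|_{L^p}\le e^{O_p(K)}\quad\text{for each }p<\infty .$$

An inhomogeneous vector of degree $O(K)$ is accessible if its components are.

**Proposition 4.**

*(a) Programs of degree $O(K)$, polynomial width and norm $e^{O(K)}$ are accessible. So are wedge products of $O(K)$ given unit vectors.*

*(b) Accessibility is preserved by $f\wedge f'$, by $\iota(f)f'$, by $\Lambda(D)f$ with $\|D\|\le2$, and by polynomial-size linear combinations of weight $e^{O(K)}$. Inner products of accessible vectors can be estimated to inverse-polynomial accuracy in polynomial time.*

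*(c) Let $r$ be a packet sum of weight $e^{O(K)}$, let $V$ be a Gaussian unitary and let $K'=O(K)$. Then $P_{K'}V^\dagger r$ is within any prescribed distance $e^{-O(K)}$ of an accessible vector of degree at most $K'$. In particular, inner products of such packet sums can be estimated to this accuracy in polynomial time.*

On $m$ modes the Fock space has polynomial dimension, so vectors can be stored explicitly.

**Proposition 5.** *Given a unit vector $v\in\Lambda^k(\mathbb C^m)$ with $k=O(K)$, one can compute in polynomial time a list of real $2m\times2m$ matrices of operator norm $O(1)$ with the following property. For each Gaussian state $g$ with $d(g,0)=O(K)$ and $|\langle g,v\rangle|\ge e^{-O(\ell)}$, with probability at least $1-e^{-m}$ some member $Z$ satisfies $\|Z-\Gamma_g\|_F^2\le C\Delta$.*

In the next two propositions, $r$ is a given packet sum of norm at most $2$ and weight at most $e^{6K}$, and $g$ is an unknown Gaussian state with $|\langle g,r\rangle|\ge\eta$.

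**Proposition 6.** *One can compute in polynomial time a list of Gaussian states which, with probability at least $1/2$, contains some $h$ with $d(g,h)\le C\Delta$.*

**Proposition 7.** *There is an absolute constant $c_0>0$ with the following property. Given a Gaussian state $h$, one can compute in polynomial time a list of packets such that, if $d(g,h)\le c_0K$, one of them satisfies $\operatorname{Re}\langle Vf,r\rangle\ge3e^{-4K}$.*

The centers already present in $r$ locate $g$ only within $80K$ excitations, which is too coarse for Proposition 7. Proposition 6 closes this gap: we choose $\kappa$ so large that $C\Delta\le c_0K$. As a result, the degree of the packets does not grow with time.

**Proposition 8.** *Given a packet sum of norm at most $2$ and weight at most $e^{5K}$, one can compute in polynomial time an $\eta$-recompression with respect to the Gaussian states. It has at most $4e^{8K}$ packets and weight at most $4e^{4K}$.*

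The Monte Carlo estimates behind Propositions 4, 7 and 8 are amplified by taking medians, and Proposition 6 by repetition, to failure probability $2^{-e^\ell}$ each. There are only polynomially many calls, so we treat these failures once, by a union bound.

## 5. Proofs for the time stepping

### 5.1 Proof of Proposition 1: Recurrence for the error

For $\chi\in\mathcal C_L$, condition (2) gives

$$\|\phi-\chi\|^2=\|\phi'-\chi\|^2+\|r\|^2+2\operatorname{Re}\langle\phi'-\chi,r\rangle\ge\|\phi'-\chi\|^2-2\eta(1+L).$$

Taking $L=0$ and $\chi=0$ gives the norm bound. Next take $\chi$ nearest to $\psi_t$. Then

$$e_t\le\|\psi_t-\chi\|+\|U_t\phi_{t-1}-\chi\|+\sqrt{2\eta(1+L)},$$

and (3) follows from the triangle inequality and $\|U_t\|\le1$. ∎

### 5.2 Proof of Proposition 8: Greedy recompression

Let $\phi$ be the input and $s=e^{-4K}$. Start with $\phi'=0$, write $r=\phi-\phi'$, and repeat the following.

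1. Estimate $\operatorname{Re}\langle\phi',r\rangle$ within $\eta/4$. If the estimate is below $-3\eta/4$, multiply $\phi'$ by $1-\eta/32$.
2. Otherwise, apply Proposition 7 to every center listed by Proposition 6. Estimate $\operatorname{Re}\langle Vf,r\rangle$ within $s$ for each resulting packet. If some estimate is at least $2s$, add $sVf$ to $\phi'$. If none is, stop.

While $\|r\|\le2$ we have $\|\phi'\|\le4$. An update in step 1 then decreases $\|r\|^2$ by at least $\eta^2/32-16(\eta/32)^2=\eta^2/64$. An update in step 2 decreases it by at least $s^2$.

Hence $\|r\|\le\|\phi\|$ throughout, the number of updates is polynomial, and at most $4/s^2$ packets are added. The weight of $\phi'$ is at most $4/s$, so that of $r$ stays below $e^{6K}$.

At termination, step 1 gives $\operatorname{Re}\langle\phi',r\rangle\ge-\eta$. By Propositions 6 and 7, no Gaussian state has overlap at least $\eta$ with $r$. ∎

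### 5.3 Proofs of Theorems 2 and 3

For Theorem 2, take $\ell=\ell_0(\kappa)+\lceil C\log(nTJL/\varepsilon)\rceil$. Set $\phi_0=\psi_0$, and obtain $\phi_t$ by recompressing $U_t\phi_{t-1}$.

A Gaussian unitary maps packets to packets, so $U_t\phi_{t-1}$ is a packet sum of weight at most $4Je^{4K}\le e^{5K}$. Its squared norm is at most $1+2\eta T\le4$. Thus Proposition 8 applies at every step, with size bounds independent of $t$. Summing (3) proves the error bound, and Proposition 4(c) gives the expectation values. ∎

For Theorem 3, let $\lambda\in[\frac12,1]$ be the largest eigenvalue of $1-H$. Set $T=\lceil C\varepsilon^{-1}\log(2/\mu)\rceil$, and choose $\ell$ as above with $\mu\varepsilon$ in place of $\varepsilon$. For each $\lambda'\in\{1,1-\varepsilon,1-2\varepsilon,\dots\}\cap[\frac14,1]$, run $T$ steps with $U=(1-H)/\lambda'$. Before each recompression, estimate the norm of its input within $0.1$, and abandon the run if the estimate exceeds $1.5$.

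If $\lambda'\ge\lambda$, Proposition 1 shows that the run is completed. Now let $\lambda'\le\lambda-\varepsilon$. Every residual satisfies

$$|\langle\psi,r\rangle|\le\eta L+2\operatorname{dist}(\psi,\mathcal C_L)\le\mu\varepsilon/2.$$

By induction, the overlaps $o_t=|\langle\psi,\phi_t\rangle|$ satisfy

$$o_t\ge(1+\varepsilon)o_{t-1}-\mu\varepsilon/2\ge(1+\varepsilon/2)o_{t-1},$$

so the run is abandoned within $T$ steps. The smallest $\lambda'$ with a completed run is therefore within $\varepsilon$ of $\lambda$. ∎

## 6. Proofs for the construction of packets

### 6.1 Proof of Proposition 4: Monte Carlo estimates

We use Gaussian hypercontractivity [23]: a polynomial $Q$ of degree $k$ in Gaussian variables satisfies $\|Q\|_{L^p}\le e^{C_pk}\|Q\|_{L^1}$.

(a) To evaluate a program at $y$, map its entries by $y^T:\mathbb C^n\to\mathbb C^k$ and multiply in the exterior algebra of dimension $2^k$. This gives $f(y)$ exactly in polynomial time. A wedge product is evaluated by a determinant. Hypercontractivity gives the moment bounds.

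(b) For $f\in\Lambda^j$, $f'\in\Lambda^k$ and $f''\in\Lambda^{j+k}$,

$$(f\wedge f')(y)=\tbinom{j+k}j^{-1/2}\sum_{|I|=j}\pm f\big((y_i)_{i\in I}\big)f'\big((y_i)_{i\notin I}\big),\qquad(\iota(f)f'')(y)=\tbinom{j+k}j^{1/2}\,\mathbb E_z\,\overline{f(z)}f''(z,y),$$

where the signs are those of the shuffles and $z$ is standard Gaussian. Use independent internal randomness for the two factors, and apply Hölder's inequality.

Next, $(\Lambda(D)f)(y)=f(D^Ty_1,\dots,D^Ty_k)$. Splitting $D^T$ into real and imaginary parts gives $2^k$ terms whose arguments are $By_i$, with $B$ real and $\|B\|\le2$. Replace each such argument by

$$\tfrac12By_i+(1-\tfrac14BB^T)^{1/2}z_i,$$

with independent standard Gaussian $z_i$, and multiply by $2^k$. The new arguments are standard Gaussian, and by multilinearity the conditional mean is unchanged.

Linear combinations are handled by the triangle inequality. Inner products are estimated by averaging $\overline XX'$.

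(c) Consider one packet $V'f$, and let $d$ be the value of $d(\cdot,\cdot)$ between its center and $V|0\rangle$. By Lemma 1,

$$\|P_{K'}V^\dagger V'f\|\le2^{K+K'}e^{-d/10}.$$

We may therefore discard the packet unless $d=O(K)$.

For the remaining packets, write $V^\dagger V'$ as in (5). Expanding the heavy rotations in normal order gives a combination of operators $e_S\wedge\iota(e_{S'})$, with number of terms, and weight, $e^{O(K)}$. The light rotations satisfy

$$\prod_{i\text{ light}}R_i=\Big(\prod_{i\text{ light}}\cos\theta_i\Big)\,e^{\omega\wedge}\,\Lambda(D')\,e^{-\iota(\omega)},$$

where $D'$ multiplies the $i$th light pair by $1/\cos\theta_i\le\sqrt2$. This identity is checked on the four states of each pair.

The vectors $\omega^j/j!$ are programs of norm at most $\prod_{i\text{ light}}\sec\theta_i=e^{O(K)}$, and only $j=O(K)$ contributes. A bounded number of the operations in (b) therefore produces $P_{K'}V^\dagger V'f$. ∎

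### 6.2 Proof of Proposition 5: List decoding on few modes

We construct an entropy functional that is nearly minimized at $\Gamma_g/4$. This places a fixed multiple of $\Gamma_g$ near a convex set of small Gaussian width, which can be covered by random sampling.

**Step 1: From overlap to an operator inequality.** By [24], for $2^{-K_1}\le\epsilon_1\le1/3$ there is a polynomial $p$ of degree $O(\sqrt{K_1\log(1/\epsilon_1)})$ with $p(0)=1$ and $|p(j)|\le\epsilon_1$ for $j=1,\dots,K_1$. Take $K_1=CK$ and $\epsilon_1=e^{-C\ell}$, with sufficiently large constants. The degree is then at most $q=\lceil C\ell\sqrt\kappa\rceil\le K_1$.

Newton's forward difference formula gives

$$|p(j)|\le\sum_{i\le q}2^i\tbinom ji\le\min\{3^j,e^{C\Delta}\},\qquad j=0,\dots,m.$$

Hence $X=p(N_g)$ has norm at most $e^{C\Delta}$, and Lemma 1 gives

$$\|Xv-\langle g,v\rangle g\|\le\epsilon_1+2^{-K_1}\|6^{N_g}v\|\le\epsilon_1+2^{-K_1}12^ke^{Cd(g,0)}\le2\epsilon_1.$$

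Thus $\|Xv\|\ge e^{-O(\ell)}$, and $\tilde g=Xv/\|Xv\|$ is within $e^{-\ell}$ of $g$ up to a phase.

We have $X=\sum_{|S|\le2q}X_S\gamma_S$ with $\sum_S|X_S|^2\le\|X\|^2$. Let $\rho$ be the average of $\gamma_Svv^\dagger\gamma_S^\dagger$ over the $e^{O(\Delta)}$ sets with $|S|\le2q$. This matrix does not depend on $g$, and the Cauchy–Schwarz inequality gives

$$\rho\succeq e^{-C\Delta}\,\tilde g\tilde g^\dagger.\tag{7}$$

**Step 2: Smoothing.** We use the fermionic Ornstein–Uhlenbeck channel $\Phi_t(\gamma_S)=t^{|S|}\gamma_S$ [25]. It is independent of the choice of orthonormal Majorana basis. It also equals $\mathbb E\,\alpha_\tau$, where $\alpha_\tau$ is the automorphism $\gamma_a\mapsto\tau_a\gamma_a$ and the signs $\tau_a$ are independent with mean $t$.

At $t=1/2$, each sign pattern has at least $4^{-m}$ times its uniform probability. Hence $\Phi_{1/2}$ maps every density matrix to one that is at least $8^{-m}$. Define

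$$W=-\log\Phi_{1/2}(\rho),\qquad F(\Gamma)=\operatorname{tr}(\sigma_\Gamma W).$$

Then

$$F(\Gamma)\ge S(\sigma_\Gamma)\ \text{ for all }\Gamma,\qquad F(\Gamma_g/4)\le S(\sigma_{\Gamma_g/4})+C\Delta.\tag{8}$$

The first inequality is the positivity of relative entropy. For the second, put $\sigma=\sigma_{\Gamma_g/4}=\Phi_{1/2}(gg^\dagger)$ and $\tilde\sigma=\Phi_{1/2}(\tilde g\tilde g^\dagger)$. These differ by at most $2e^{-\ell}$ in trace norm, while $\|W\|,\|\log\sigma\|\le3m$. By (7) and the operator monotonicity of the logarithm,

$$\operatorname{tr}\sigma W\le\operatorname{tr}\tilde\sigma W+1\le S(\tilde\sigma)+C\Delta\le-\operatorname{tr}\tilde\sigma\log\sigma+C\Delta\le S(\sigma)+C\Delta+1 .$$

**Step 3: The gradients of $F$.** Define $\partial_a\gamma_S=\gamma_a\gamma_S$ if $a\in S$, and $\partial_a\gamma_S=0$ otherwise. On operators of definite parity, $\partial_a$ is half a commutator or anticommutator with $\gamma_a$, so it does not increase the norm.

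Let $\alpha_a$ flip only $\gamma_a$. At $t=1/2$, flipping one sign changes the probability of a pattern by a factor between $1/3$ and $3$. Operator monotonicity therefore gives $\|W-\alpha_aW\|\le\log3$. Since $W-\alpha_aW=2\gamma_a\partial_aW$, we obtain $\|\partial_aW\|\le1$. This holds in every orthonormal Majorana basis.

Let $s=2^{-1/2}$, and now let the signs have mean $s$. The variables $\chi_b=(\tau_b-s)/s$ are orthonormal, and $\mathbb E[\chi_b\alpha_\tau(Y)]=\gamma_b\partial_b\Phi_sY$ for every operator $Y$. Bessel's inequality yields

$$\sum_b(\partial_b\Phi_sY)^\dagger(\partial_b\Phi_sY)\preceq\|Y\|^2 .$$

The operators $B_{ab}=-2i\,\partial_b\partial_a\Phi_sW$ are Hermitian and antisymmetric in $(a,b)$. Using $\partial_a\Phi_s=s\Phi_s\partial_a$ and $Y=\partial_aW$, we find

$$\sum_{a<b}B_{ab}^2\preceq Cm.\tag{9}$$

Write $y\cdot z=\sum_{a<b}y_{ab}z_{ab}$ and $|y|^2=y\cdot y$. Consider the compact convex set

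$$\mathcal K=\{(\operatorname{tr}\varrho B_{ab})_{a,b}:\ \varrho\text{ a density matrix}\}.$$

Its elements have bounded entries in every orthonormal basis, and hence operator norm $O(1)$.

The expansion of the Pfaffian gives $\partial\operatorname{tr}(\sigma_\Gamma Y)/\partial\Gamma_{ab}=-i\operatorname{tr}(\sigma_\Gamma\partial_b\partial_aY)$. For $\|\Gamma\|\le1/2$ we have $F(\Gamma)=\operatorname{tr}(\sigma_{2\Gamma}\Phi_sW)$, and therefore $\nabla F(\Gamma)\in\mathcal K$.

**Step 4: The covariance is near $\mathcal K$.** By (4), the entropy has bounded Hessian with respect to $|\cdot|$ on $\|\Gamma\|\le1/2$. Its gradient at $\Gamma_g/4$ is $w=-\beta\Gamma_g$, where $\beta=\operatorname{artanh}\frac14$. For antisymmetric $y$ with $\|y\|\le1/4$, the mean value theorem and (8) give

$$\max_{z\in\mathcal K}z\cdot y\ge F(\Gamma_g/4+y)-F(\Gamma_g/4)\ge w\cdot y-C|y|^2-C\Delta.$$

Let $z_*$ be the point of $\mathcal K$ nearest to $w$. Take $y=c(w-z_*)$ with a small constant $c$, which is admissible because $\|w-z_*\|=O(1)$. The maximum is attained at $z_*$, so $(c-Cc^2)|w-z_*|^2\le C\Delta$. Thus

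$$|w-z_*|^2\le C\Delta.\tag{10}$$

**Step 5: Covering $\mathcal K$.** For independent standard Gaussians $\xi_{ab}$, $a<b$, the matrix Gaussian series bound [26] and (9) give

$$\mathbb E\Big\|\sum\xi_{ab}B_{ab}\Big\|\le\Big(2\log(2^{m+1})\,\Big\|\sum B_{ab}^2\Big\|\Big)^{1/2}\le Cm.$$

Let $z(Y)$ be the Euclidean projection of $Y/\kappa^2$ onto $\mathcal K$. If $Y=\kappa^2z_*+\xi$, the variational inequality for the projection gives

$$|z(Y)-z_*|^2\le\kappa^{-2}\,\xi\cdot(z(Y)-z_*)\le2\kappa^{-2}\Big\|\sum\xi_{ab}B_{ab}\Big\|.$$

So $|z(Y)-z_*|^2\le C\ell$ with probability at least $1/2$. The density of this shifted law with respect to the standard Gaussian law has second moment $e^{\kappa^4|z_*|^2}$. By Cauchy–Schwarz, the same event has probability at least $\frac14e^{-C\kappa^4m}$ when $Y$ is standard Gaussian.

The algorithm draws polynomially many standard Gaussian $Y$ and lists the matrices $-z(Y)/\beta$. It suffices to find a point of $\mathcal K$ within distance one of each projection. The Frank–Wolfe method does this in $O(m)$ iterations, since $\mathcal K$ has squared diameter $O(m)$ and linear optimization over $\mathcal K$ is an eigenvector problem of size $2^m$. The claim follows from (10). ∎

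### 6.3 Proof of Proposition 6: List decoding on many modes

A *sketch* is a real $m\times n$ matrix $A$ with independent $\mathcal N(0,1/m)$ entries. Write $X_A=AXA^T$. For a matrix consisting of $2\times2$ blocks, this operation is applied to each block. The *corner* $Z^\circ$ of a $2m\times2m$ matrix keeps the first $m/2$ rows and columns of each block. The next two lemmas are proved in Appendix B.

**Lemma 2.** *Let $d(g,0)=O(K)$ and $x=\Gamma_g-\Gamma_0$. With probability at least $1-e^{-cm}$, we have $\|x_A\|\le C$, and $\Lambda(A)g$ is either zero or proportional to a Gaussian state $g'$ with*

$$d(g',0)\le CK,\qquad\|\Gamma_{g'}-\Gamma_0-x_A\|_F^2\le C\ell.$$

**Lemma 3.** *(a) Let $A'$ consist of $m/2$ rows of a sketch. Each real $2n\times2n$ matrix $y$ satisfies $\|y_{A'}\|_F\ge c_1\|y\|_F$ with probability at least $1-e^{-cm}$, where $c_1>0$ is absolute.*

*(b) Let $O$ be Haar distributed on $SO(m)$. Each real $2m\times2m$ matrix $D$ with $\|D\|=O(1)$ satisfies $\|D\|_F\le C(\|(D_O)^\circ\|_F+\sqrt\ell)$ with probability at least $1-2e^{-cm\ell}$.*

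**Step 1: Reduction to one degree.** Some packet $Vf$ of $r$ has overlap at least $e^{-7K}$ with $g$. Lemma 1 gives $d(g,V|0\rangle)\le80K$. We try every packet and transform by $V^\dagger$, so we may assume $d(g,0)\le80K$.

By Lemma 1, $\|(1-P_{K'})g\|\le e^{-K}$ for some $K'=O(K)$. Apply Proposition 4(c), try each degree $k\le K'$, and divide by $3$. One of these choices gives an accessible $v\in\Lambda^k(\mathbb C^n)$ with

$$\|v\|\le1,\qquad|\langle g,v\rangle|\ge e^{-2\ell}.$$

It remains to estimate $x=\Gamma_g-\Gamma_0$.

**Step 2: Sketches that preserve the overlap.** On $\Lambda^j$ we have

$$\mathbb E\,\Lambda(A)^\dagger\Lambda(A)=\prod_{i=0}^{j-1}(1-i/m).$$

Indeed, the off-diagonal entries vanish by sign symmetry, and the diagonal entries are expected Gram determinants. The product lies in $[0,1]$, and for $j=k$ it is at least $e^{-k^2/m}=e^{-O(\ell)}$.

Write $g_A=\Lambda(A)g$, $v_A=\Lambda(A)v$ and $Q=|\langle g_A,v_A\rangle|$. Then $a\le\mathbb EQ\le1$ with $a=e^{-C\ell}$, and hypercontractivity gives $\mathbb EQ^2\le e^{CK}$. Call $A$ *good* if

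$$Q\ge\tfrac a6\,(1+\|g_A\|^2+\|v_A\|^2).$$

The right side has mean at most $a/2$, so $\mathbb E[Q\mathbf 1_{\rm good}]\ge a/2$. By Cauchy–Schwarz, $A$ is good with probability at least $p_0=e^{-CK}$.

For a good sketch, $g'=g_A/\|g_A\|$ satisfies $|\langle g',v_A\rangle|\ge\frac a5(1+\|v_A\|)$. Each coordinate of $v_A$ equals $\sqrt{k!/m^k}$ times $v$ evaluated at $k$ distinct rows of $\sqrt mA$. By averaging, we obtain in polynomial time a vector $\hat v$ with $\|\hat v-v_A\|\le a/10$, except with probability $e^{-m}$. Then $|\langle g',\hat v\rangle|\ge\frac a{10}\|\hat v\|>0$.

Apply Proposition 5 to $\hat v/\|\hat v\|$ and subtract $\Gamma_0$ from the outputs. By Lemma 2, outside an event of probability $e^{-cm}$, a good sketch yields a list containing a matrix within Frobenius distance $\epsilon_*=C\sqrt\Delta$ of $x_A$.

**Step 3: Matching the lists.** Draw $A_0,A_1,\dots,A_M$ independently, each consisting of $m/2$ rows of a sketch, where $M=\lceil Cn^4/p_0^2\rceil$. Let $S_i$ be $A_0$ stacked above $A_i$. Draw independent Haar matrices $O_i\in SO(m)$, apply Step 2 to $O_iS_i$, and rotate the resulting list back by $O_i^T$. Call this list $\mathcal L_i$. Note that $O_iS_i$ is good exactly when $S_i$ is.

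Repeat the entire construction $\lceil20/p_0\rceil$ times. The total number of sketches is $e^{O(K)}$, while $m=2\kappa K$. For large $\kappa$, with probability at least $0.99$, none of the exceptional events in Step 2 occurs.

For each $i$, the sketch $O_iS_i$ is independent of $O_i$. Hence the differences between the unrotated list elements and $x_{O_iS_i}$ are independent of $O_i$. They have operator norm $O(1)$. Lemma 3(b) and a union bound give, with probability at least $0.99$,

$$\|Z-x_{S_i}\|_F\le C\big(\|Z^\circ-x_{A_0}\|_F+\sqrt\ell\big)\qquad\text{for all }i\text{ and }Z\in\mathcal L_i.\tag{11}$$

Here we used that $m\ell$ is quadratic in $\ell$, while the logarithm of the total list size is linear in $\ell$.

With probability at least $p_0/2$ over $A_0$, the conditional probability that $S_i$ is good is at least $p_0/2$. Such an $A_0$ occurs in some repetition with probability at least $0.99$. Consider the first such repetition. By the Chernoff bound, with probability at least $0.99$ it contains at least $p_0M/4$ good sketches.

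The algorithm tries the corner $Y$ of every list element. For each $Y$, it forms the set $I$ of indices for which some $Z_i\in\mathcal L_i$ satisfies $\|Z_i^\circ-Y\|_F\le2\epsilon_*$, and selects one such $Z_i$. Some choice of $Y$ is within $\epsilon_*$ of $x_{A_0}$. For this choice $I$ contains every good index, and (11) gives

$$|I|\ge p_0M/4,\qquad\|Z_i-x_{S_i}\|_F\le C\epsilon_*\quad(i\in I).\tag{12}$$

**Step 4: Regression.** Consider the sets $\{A':\|y_{A'}\|_F^2<c_1^2\|y\|_F^2\}$, indexed by $y$. They are negativity sets of functions in a linear space of dimension at most $16n^4$, so their VC dimension is at most $16n^4$. By the VC theorem [27], with probability at least $0.99$ their empirical frequencies in $A_1,\dots,A_M$ differ from their probabilities by at most $C\sqrt{n^4/M}\le p_0/16$, uniformly in $y$.

By Lemma 3(a), each of these probabilities is at most $p_0/16$. Hence, for every $y$, at least half of the indices in $I$ satisfy $\|y_{S_i}\|_F\ge\|y_{A_i}\|_F\ge c_1\|y\|_F$.

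Let $\hat x$ minimize $\sum_{i\in I}\|\hat x_{S_i}-Z_i\|_F^2$. Since least squares is an orthogonal projection, (12) gives

$$\tfrac12c_1^2|I|\,\|\hat x-x\|_F^2\le\sum_{i\in I}\|(\hat x-x)_{S_i}\|_F^2\le\sum_{i\in I}\|Z_i-x_{S_i}\|_F^2\le C|I|\Delta.$$

Round $\Gamma_0+\hat x$ to a nearest antisymmetric orthogonal matrix, using the normal form of its antisymmetric part. This at most doubles the distance to $\Gamma_g$. The result is the covariance of some $h$ or $\gamma_1h$, and these two covariances differ by $O(1)$ in Frobenius norm. Therefore $d(g,h)\le C\Delta$. ∎

### 6.4 Proof of Proposition 7: A packet near a given center

We transform to the frame in which $h=|0\rangle$. Let $\tilde r$ be an accessible vector of degree at most $K$ within $e^{-5K}$ of $P_Kr$, so that $\|\tilde r\|\le3$. For small $c_0\le1$, Lemma 1 gives $\|(1-P_K)g\|\le e^{-K}$. Hence $|\langle P_Kg,\tilde r\rangle|\ge\eta/2$.

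**Step 1: A correlated product.** Let $\omega$ be as in (6), and put $B=\iota(\omega)$. The anticommutation relations give $[B,B^\dagger]\preceq\|\omega\|^2$, and Cauchy–Schwarz gives $B^\dagger B\preceq\|\omega\|^2N/2$. Since $\|\omega\|^2\le K$, multiplication by $\omega/K$ is a contraction on degrees at most $K$.

Up to a scalar of modulus at most one,

$$g=\prod_{i\text{ heavy}}(\cos\theta_i+\sin\theta_i\,b_i^\dagger)\;\sum_j\frac{K^j}{j!}(\omega/K)^j .$$

Thus $P_Kg$ is a combination, of weight at most $2^Ke^K$, of products $\nu_1\wedge\cdots\wedge\nu_j$ with $2j\le K$. Each $\nu_i\wedge{}$ is a contraction on degrees at most $K$, and in particular $\|\nu_i\|\le1$. One of these products has overlap at least $a=e^{-3K}$ with $\tilde r$. We try each $j$, and replace $\tilde r$ by its component of degree $2j$.

**Step 2: Following the unknown product.** Put $\zeta=a/(3K)$. Starting from $F_0=1$, we construct contractions $F_i:\mathbb C^{w_i}\to\Lambda^{2i}$ of the form $F_i=F_{i-1}\wedge\Omega_i$.

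Define $G(u\otimes\nu)=F_{i-1}u\wedge\nu$ on $\mathbb C^{w_{i-1}}\otimes\Lambda^2$. By Proposition 4, we can compute a Hermitian matrix $\hat G$ with

$$G^\dagger G+\zeta^2\preceq\hat G\preceq G^\dagger G+3\zeta^2.$$

Then $F'=G\hat G^{-1/2}$ is a contraction. The Hermitian form $Q(u')=\|\iota(F'u')\tilde r\|^2$ has trace at most

$$\sum_{|S|=2i}\|\iota(e_S)\tilde r\|^2=\tbinom{2j}{2i}\|\tilde r\|^2\le9\cdot2^K.$$

Estimate $Q$ within $\zeta^2$ in operator norm. Let $F_i$ be the restriction of $F'$ to the eigenvectors whose estimated eigenvalues are at least $2\zeta^2$. Then $w_i\le9\cdot2^K/\zeta^2\le e^{8K}$, and $Q(u')\le3\zeta^2\|u'\|^2$ on the discarded subspace. All columns are explicit programs of norm at most one, so the cost of these estimates does not compound with $i$.

We claim that there are vectors $u_i$ with

$$\|u_i\|^2\le(1+3\zeta^2)^i\le2,\qquad|\langle F_iu_i\wedge\nu_{i+1}\wedge\cdots\wedge\nu_j,\ \tilde r\rangle|\ge a-3i\zeta .$$

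Take $u_0=1$. Given $u_{i-1}$, set $u'=\hat G^{1/2}(u_{i-1}\otimes\nu_i)$. Then $F'u'=F_{i-1}u_{i-1}\wedge\nu_i$ and $\|u'\|^2\le(1+3\zeta^2)\|u_{i-1}\|^2$. Let $u_i$ be the retained part of $u'$. Since $\|\nu_{i+1}\wedge\cdots\wedge\nu_j\|\le1$, discarding the rest changes the overlap by at most $\sqrt6\,\zeta$. This proves the claim.

At $i=j$ we obtain $\|F_j^\dagger\tilde r\|\ge a/3$. Estimate the vector $F_j^\dagger\tilde r$ within $a/12$, and let $u$ be the normalized estimate. The program $f=F_ju$ has norm at most one, and

$$\operatorname{Re}\langle f,r\rangle\ge a/6-e^{-5K}\ge3e^{-4K}.\qquad∎$$

## 7. Conclusion

We have shown that fermionic evolutions whose states have polynomial Gaussian extent can be simulated classically in polynomial time, however many interacting gates they contain. The same holds for guided ground energy estimation when only the ground state has polynomial extent. Our results concern the $\ell^1$ norm of the coefficients. They leave open the case of few Gaussian states with arbitrarily large coefficients, as well as sampling and practical exponents.

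## Appendix A. Proof of Lemma 1

Take $h=|0\rangle$. By (5), both norms factorize over the pairs. An unpaired mode, and the one-particle sector of a pair, contribute at most one. On the even sector of a pair, the operator is $\operatorname{diag}(1,a)\,\mathrm{Rot}(\theta)\operatorname{diag}(1,b)$ up to a unitary factor. With $s=\sin^2\theta$, its norm is

$$\tfrac12\sqrt{(1+ab)^2(1-s)+(a+b)^2s}+\tfrac12\sqrt{(1-ab)^2(1-s)+(a-b)^2s}.$$

For $a=b=1/4$, this is at most $\frac{17}{32}+\frac{15}{32}\sqrt{1-s}\le1-\frac{15}{64}s$. This bound also dominates the one-particle contribution $1/4$. For $a=36$ and $b=1/144$, the norm is a smooth function of $s\in[0,1]$ that equals $1$ at $s=0$, so it is at most $1+Cs$.

Multiplying over the pairs and using $d=2\sum_i\sin^2\theta_i$ proves both estimates. Exchanging $g$ and $h$ in the second gives $\|6^Ng\|\le e^{Cd(g,0)}$, and the tail bound follows. ∎

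## Appendix B. Estimates for random sketches

### B.1 Concentration

Call a complex $n\times n$ matrix $X$ *tame* if $\|X\|=O(1)$, $\|X\|_F^2=O(K)$ and $|\operatorname{tr}X|=O(K)$. Adjoints and products of tame matrices are tame. We claim that, for tame $X$ and $Y$, with probability at least $1-e^{-cm}$,

$$\|X_A\|\le C,\qquad\|X_A\|_F^2\le CK,\qquad\|X_AY_A-(XY)_A\|_F^2\le C\ell.\tag{13}$$

For the first bound we may assume that $X$ is real. For real unit vectors $u,w$, the variable $u^TX_Aw$ has mean $O(K/m)$. By the Hanson–Wright inequality [27], it deviates by $t$ with probability at most $2\exp(-c\min\{t^2m^2/K,\ tm\})$. A union bound over two $1/4$-nets proves the first bound. Applying it to $XX^\dagger$ and $X^\dagger X$ also gives $\|AX\|,\|XA^T\|\le C$.

Since

$$X_A-X_{A'}=(A-A')XA^T+A'X(A-A')^T,$$

the two Frobenius norms in (13) are $O(1)$-Lipschitz functions of $A$ on a set of probability at least $1-e^{-cm}$. Two sets of sketches at Frobenius distance $t$ have probabilities whose product is at most $e^{-mt^2/4}$ [28]. By Markov's inequality, it therefore suffices to prove the remaining bounds in expectation.

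Directly, $\mathbb E\|X_A\|_F^2\le2\|X\|_F^2+|\operatorname{tr}X|^2/m$. For the last bound, let $a_i$ be the rows of $A$. The $(i,j)$ entry of $X_AY_A-(XY)_A$ is $\sum_l\xi_l$, where

$$\xi_l=(a_i^TXa_l)(a_l^TYa_j)-m^{-1}a_i^TXYa_j .$$

For tame $X$, the $L^4$ norm of $a_i^TXa_l$ is $O(\sqrt K/m)$ if $i\ne l$, and $O(K/m)$ if $i=l$.

Given $a_i$ and $a_j$, the terms with $l\notin\{i,j\}$ are independent and centered, so their sum has second moment $O(K^2/m^3)$. The other terms have second moment $O(K^3/m^4)$ if $i\ne j$, and $O(K^4/m^4)$ if $i=j$. Summing over $i$ and $j$ gives $O(K^2/m)=O(\ell)$. This proves (13).

### B.2 Proof of Lemma 2

The blocks of $x$ are tame. Indeed, $\|x\|\le2$ and $\|x\|_F^2=8d(g,0)$, the diagonal blocks are traceless, and the other two have traces $\pm2d(g,0)$. Hence $\|x_A\|\le C$ and $\|x_A\|_F^2\le CK$ by (13).

Describe a linear combination of Majorana operators by its coordinates $(w,u)$ in $\sum_j(w_jc_j+u_jc_j^\dagger)$. Up to a scalar, this change of coordinates is unitary and acts only on the block index, so it commutes with sketching. In these coordinates $\Pi_0=\operatorname{diag}(1,0)$, and $\mathcal X=\Pi_g-\Pi_0$ has tame blocks.

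On a light pair in (5), an element of $\operatorname{Ann}(g)$ satisfies $u_{2i-1}=w_{2i}\tan\theta_i$ and $u_{2i}=-w_{2i-1}\tan\theta_i$. On an unpaired mode, $u$ vanishes. Therefore

$$u=Eu+\Omega w\qquad\text{for all }(w,u)\in\operatorname{Ann}(g),\tag{14}$$

where $E$ is the orthogonal projector onto the heavy modes and $\Omega$ is antisymmetric. Both matrices are tame.

The range of $E$ lies in the complexification of a real space of dimension $O(K)$. Since $m=2\kappa K$, the standard bound on the smallest singular value of a Gaussian matrix [27] gives $\|Au\|\ge\|u\|/2$ on this range, with probability at least $1-e^{-cm}$.

Suppose that $\Lambda(A)g\ne0$, and let $g'$ be its normalization. The pairs $(w,u)\in\mathbb C^m\oplus\mathbb C^n$ with $(A^Tw,u)\in\operatorname{Ann}(g)$ form a space of dimension at least $m$. For each of them, $z=(w,Au)$ annihilates $g'$, because

$$\sum_j\big(w_jc_j+(Au)_jc_j^\dagger\big)\Lambda(A)=\Lambda(A)\sum_j\big((A^Tw)_jc_j+u_jc_j^\dagger\big).$$

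By (14), $AEu=Au-\Omega_Aw$, so $\|Eu\|\le C\|z\|$. The map $(w,u)\mapsto z$ is therefore injective. It follows that $g'$ is Gaussian and that these $z$ form all of $\operatorname{Ann}(g')$. Moreover,

$$u=EA^Tb+\Omega A^Tw,$$

where $b$ depends linearly on $z$ and $\|b\|\le2\|Eu\|\le C\|z\|$.

Put $D=\Pi_0+\mathcal X_A-\Pi_{g'}$ and $\mathcal A=\operatorname{diag}(A,A)$. Since $\mathcal X(A^Tw,u)=(0,u)$, we have

$$Dz=\mathcal A\mathcal X\big(0,(A^TA-1)u\big).$$

Each block component of this vector has the form

$$\big(X_AE_A-(XE)_A\big)b+\big(X_A\Omega_A-(X\Omega)_A\big)w,$$

where $X$ is a block of $\mathcal X$. By (13), $\|D\Pi_{g'}\|_F^2\le C\ell$.

In Majorana coordinates, $D=\frac i2(\Gamma_0+x_A-\Gamma_{g'})$ is purely imaginary and $\overline{\Pi_{g'}}=1-\Pi_{g'}$. Complex conjugation thus gives the same bound for $D(1-\Pi_{g'})$. This proves the covariance estimate. Together with $\|x_A\|_F^2\le CK$, it gives $d(g',0)\le CK$. ∎

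### B.3 Proof of Lemma 3

(a) It suffices to consider the largest block $X$ of $y$, normalized so that $\|X\|_F=1$. The off-diagonal entries give $\mathbb E\|X_{A'}\|_F^2\ge c$. By hypercontractivity and the Paley–Zygmund inequality, $\|X_{A'}\|_F\ge c'$ with probability bounded below by a positive constant.

The matrices $XX^T$ and $X^TX$ are tame. As in Section B.1, $\|X_{A'}\|_F$ is therefore $O(1)$-Lipschitz outside a set of probability $e^{-cm}$. The two-set inequality used there gives $\|X_{A'}\|_F\ge c'/2$ with probability at least $1-e^{-cm}$.

(b) Let $F(O)=\|(D_O)^\circ\|_F$. In each block of $D_O$, the diagonal entries have equal second moments, and so do the off-diagonal entries. The corner contains at least one fifth of the entries of each kind. Hence $\mathbb EF^2\ge\|D\|_F^2/5$.

The function $F$ is $O(1)$-Lipschitz in the Frobenius metric. Concentration on $SO(m)$ [29] gives $\mathbb P(|F-\mathbb EF|>t)\le2e^{-cmt^2}$. In particular $\operatorname{Var}F=O(1/m)$, and taking $t=\sqrt\ell$ proves the claim. ∎
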